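\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoremU}{Theorem}
\newtheorem*{corU}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\oo}{\mathfrak o}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\hh}{\mathrm h}
\newcommand{\dlog}{\operatorname{dlog}}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Local Uniformization of the Cotangent Sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

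\begin{abstract}
We prove that every valuation centered on a variety over an algebraically closed field of characteristic zero has a center on a smooth birational model where the pulled-back cotangent sheaf is generated by differentials of monomials. This settles the local form of the Hsiang--Pati problem for such varieties in all dimensions.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Fix an algebraically closed field $k$ of characteristic zero, a variety $X$ over $k$ of dimension $n$ with function field $K$, and a closed set $Z\ne X$ containing the singular locus of $X$. (Varieties are integral and separated. The main case is $Z=\operatorname{Sing}X$.) A \emph{chart} is a birational morphism $\sigma\colon U\to X$ from a smooth variety such that $D:=\sigma^{-1}(Z)$ is the support of a simple normal crossings divisor and $\sigma$ restricts to an open immersion $U\setminus D\to X\setminus Z$. A \emph{resolution} is a chart with $\sigma$ proper.

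A chart yields a morphism $\sigma^*\Omega_X\to\Omega_U(\log D)$, whose image is the \emph{pulled-back cotangent sheaf}. For $j=1,\dots,n$ the $j\times j$ minors of this morphism generate an ideal sheaf $J_j$ on $U$; these are the \emph{logarithmic Fitting ideals} of $\sigma$. We call the chart \emph{monomial} at a point if each $J_j$ is generated there by a monomial in local equations for the components of $D$. By \cite{BBGM}, this holds at a closed point iff there are \'etale coordinates $x_1,\dots,x_e,u_1,\dots,u_{n-e}$ at that point, with $D=\{x_1\cdots x_e=0\}$, in which the pulled-back cotangent sheaf has generators
\[
d(x^{\alpha_1}),\ \dots,\ d(x^{\alpha_e}),\quad d(x^{\beta_1}u_1),\ \dots,\ d(x^{\beta_{n-e}}u_{n-e}),
\]
where $\alpha_1,\dots,\alpha_e\in\N^e$ are linearly independent and the $\alpha_i,\beta_j\in\N^e$ are pairwise comparable in the product ordering. These are \emph{Hsiang--Pati coordinates}. The Hsiang--Pati problem asks for a resolution that is monomial everywhere. We solve its local form:

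\begin{theoremU}
Every valuation of $K$ over $k$ with a center on $X$ has a center on a chart that is monomial at all of its points.
\end{theoremU}

\noindent
This is related to the Hsiang--Pati problem as Zariski's local uniformization \cite{Z} is related to resolution of singularities. The rank of the valuation is arbitrary, nothing is modified outside $Z$, and no ramified covers or orbifolds occur in the conclusion.

Hsiang and Pati \cite{HP} introduced their coordinates on normal surfaces in order to compute $L^2$-cohomology, in connection with a conjecture of Cheeger, Goresky and MacPherson \cite{CGM}; see also Pardon and Stern \cite{PS}. Belotto da Silva, Bierstone, Grandjean and Milman \cite{BBGM} conjectured that monomial resolutions always exist, and constructed them for $n\le 3$. The closest work in higher dimension is the recent preprint of Jiang \cite{J}, which resolves the second logarithmic Fitting ideal locally. The theorem treats all these ideals at once, and to our knowledge it is new for every $n\ge4$. Cutkosky's local monomialization \cite{Cu} does not give it directly: that result also blows up the target of a morphism, and this changes the sheaf being pulled back.

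We build the chart one variable at a time, as is usual in local uniformization \cite{Z,KK}. A generator $f_i$ of the coordinate ring is replaced by $f_i-a_i$, where $a_i$ is algebraic over $k(f_1,\dots,f_{i-1})$ and close to $f_i$. The difficulty is that $da_i$ has to be an integral combination of $df_1,\dots,df_{i-1}$, since otherwise the substitution changes the sheaf.

The tool that overcomes this is the theorem of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH} that a continuous derivation extends \emph{strictly}, that is, with the same bounds, to a spherically complete immediate extension. In Section~\ref{sec:dist} we use it as a Hahn--Banach theorem for derivations, to show that the distance from $f$ to a subfield can be read off from $df$. (This is close in spirit to Temkin's K\"ahler seminorm \cite{Te} and to the study of differentials of valuation rings in \cite[Chapter~6]{GR}.) The choice of the $f_i$ and $a_i$ then becomes linear algebra, carried out in Section~\ref{sec:order}. Section~\ref{sec:coord} turns these choices into coordinates. In Section~\ref{sec:coarse} we coarsen the valuation in order to leave $X\setminus Z$ untouched, and in Section~\ref{sec:descent} we descend from the algebraic closure of $K$ to $K$.

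The following consequence is derived in Section~\ref{sec:cover}.

\begin{corU}
There are finitely many resolutions $\sigma_i\colon X_i\to X$ and open sets $U_i\subseteq X_i$ such that $\sigma_i$ is monomial on $U_i$ and every valuation of $K$ over $k$ centered on $X$ is centered on some $U_i$. If $k=\C$, then every compact subset of $X(\C)$ is covered by the images of compact subsets of the $U_i(\C)$.
\end{corU}

\subsection*{What is not proved}
We do not obtain a single resolution that is monomial everywhere, so the global conjecture of \cite{BBGM} is not settled for $n\ge4$. We do not claim that our charts are composites of blow-ups with smooth centers, and we do not treat general analytic spaces.

\subsection*{Notations and conventions}
All fields contain $k$, and all valuations and derivations are trivial on $k$. For a valued field we write $v$, $\Gamma$, $\OO$, $\oo$ for its valuation, value group, valuation ring and maximal ideal, with a subscript when another field is meant. We use
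\[
a\preceq b\ :\Leftrightarrow\ va\ge vb,\qquad a\prec b\ :\Leftrightarrow\ va>vb,\qquad a\asymp b\ :\Leftrightarrow\ va=vb .
\]
An extension of valued fields is \emph{immediate} if it changes neither the value group nor the residue field. For a field $L$ we let $\Omega_L$ be its space of K\"ahler differentials over $k$, and $\dlog h:=dh/h$ for $h\in L^\times$. Given a derivation $\partial$, we put $h^\dagger:=\partial h/h$.

\section{Preliminaries}\label{sec:prelim}

\noindent
\emph{In this section and the next, $L$ is an algebraically closed valued field with residue field $k$.}

\subsection*{Strict extensions}
A derivation $\partial$ on a valued field $F$ is continuous if $\partial\oo_F\subseteq\phi\oo_F$ for some $\phi\in F^\times$. Here is the main theorem of \cite{ADH}.

\begin{theorem}\label{strict}
Let $F$ be a valued field of equicharacteristic zero with a continuous derivation $\partial$. Then $\partial$ extends to a derivation on some spherically complete immediate extension $F^*$ of $F$ in such a way that for all $\phi\in F^\times$,
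\[
\partial\oo_F\subseteq\phi\oo_F\ \Rightarrow\ \partial\oo_{F^*}\subseteq\phi\oo_{F^*},\qquad
\partial\OO_F\subseteq\phi\oo_F\ \Rightarrow\ \partial\OO_{F^*}\subseteq\phi\oo_{F^*}.
\]
\end{theorem}

\noindent
By Kaplansky \cite{Ka}, every immediate valued field extension of $F$ embeds over $F$ into $F^*$.

\subsection*{Henselian subrings}
For a $k$-subalgebra $B$ of $\OO$, let $B^{\hh}$ be the smallest henselian local subring of $\OO$ that contains $B$ and is dominated by $\OO$. It is the image in $\OO$ of the henselization of $B_{B\cap\oo}$. Its units are its elements of value $0$. We use the following standard facts.
\begin{enumerate}
\item[(H1)] The operation $B\mapsto B^{\hh}$ commutes with directed unions.
\item[(H2)] If the tuple $y$ in $\oo$ is algebraically independent over $k$, then $k\langle y\rangle:=k[y]^{\hh}$ is the regular local ring of algebraic power series in $y$, and $k\langle y\rangle=k\langle\tilde y\rangle$ for any regular system of parameters $\tilde y$ of this ring.
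\item[(H3)] If $F$ is a subfield of $L$ with divisible value group, then $\OO_F^{\hh}$ is the valuation ring of the algebraic closure of $F$ in $L$.
\end{enumerate}
Here (H3) holds because henselian fields of residue characteristic zero are defectless.

\begin{lemma}\label{etale}
Let $y$ be as in \textup{(H2)}, and let $F$ be a finite extension of $k(y)$ inside the fraction field of $k\langle y\rangle$. Let $B$ be the integral closure of $k[y]$ in $F$ and $\fq:=B\cap\oo$. Then $B_\fq=F\cap k\langle y\rangle$, and $k\langle y\rangle$ is the henselization of $B_\fq$. In particular, $B$ is \'etale over $k[y]$ at $\fq$.
\end{lemma}

\begin{proof}
The ring $k\langle y\rangle$ is normal, so it contains $B_\fq$. The henselization of the normal ring $B_\fq$ is a domain. It is finite over $k\langle y\rangle$ and admits a $k\langle y\rangle$-algebra morphism to $k\langle y\rangle$, so it equals $k\langle y\rangle$. Faithful flatness gives $B_\fq=F\cap k\langle y\rangle$.
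\end{proof}

\subsection*{Positive bases}
The next fact goes back to Zariski's use of the Perron algorithm; see \cite{Z,KK}.

\begin{lemma}\label{perron}
Given finitely many elements $\ge0$ of a finitely generated ordered abelian group, there is a basis of that group consisting of positive elements in which the given elements have coordinates in $\N$.
\end{lemma}

\section{Distances and Differentials}\label{sec:dist}

\noindent
\emph{In this section $E$ is an algebraically closed subfield of $L$, $f\in L$, and $g\in L^\times$.} We first separate $f$ from $E$ by a derivation.

\begin{lemma}\label{separate}
Suppose $f-a\succ g$ for all $a\in E$. Then there are a valued field extension $L^*$ of $L$ and a derivation $\partial\colon L\to L^*$ such that
\[
\partial E=0,\qquad \partial f=1,\qquad h^\dagger\prec 1/g\ \text{ for all }h\in L^\times .
\]
\end{lemma}

\begin{proof}
Note that $f$ is transcendental over $E$. Consider the pairs $(F,\partial)$ where $F$ is a subfield of $L$ containing $E(f)$, and $\partial\colon F\to F$ is a derivation with $\partial E=0$, $\partial f=1$, and $h^\dagger\prec1/g$ for all $h\in F^\times$. One such pair is $\big(E(f),\partial/\partial f\big)$, since in that field each $h^\dagger$ is a sum of terms $\pm1/(f-a)$ with $a\in E$. Zorn's Lemma gives a maximal pair $(F,\partial)$.

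We claim that $\Gamma_F=\Gamma$. Suppose $\gamma\in\Gamma\setminus\Gamma_F$, and let $N\le\infty$ be its order modulo $\Gamma_F$. Take $y\in L$ with $vy=\gamma$, and with $y^N\in F$ if $N$ is finite. Extend $\partial$ to $F(y)$, setting $\partial y=0$ if $N=\infty$. In both cases $y^\dagger\prec1/g$. The nonzero terms of a sum $h=\sum_{i<N}h_iy^i$ with $h_i\in F$ have distinct values, so they are all $\preceq h$. Since
\[
\partial h\ =\ \sum_{h_i\ne0}(h_i^\dagger+iy^\dagger)\,h_iy^i,
\]
we get $h^\dagger\prec1/g$ if $h\ne0$. The same then holds for quotients of such sums. This contradicts maximality and proves the claim.

Thus $L$ is an immediate extension of $F$. Take $\phi\in F^\times$ with $\phi\asymp1/g$. Then $\partial\OO_F\subseteq\phi\oo_F$, so Theorem~\ref{strict} gives $F^*$ with $\partial\OO_{F^*}\subseteq\phi\oo_{F^*}$. Each nonzero $h\in F^*$ is the product of an element of $F^\times$ and a unit of $\OO_{F^*}$, and so $h^\dagger\prec\phi$. Now embed $L$ over $F$ into $L^*:=F^*$.
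\end{proof}

\noindent
Let $M\subseteq\Omega_L$ be the $\OO$-module generated by the forms $\dlog h$ with $h\in L^\times$, and let $L\,dE$ be the $L$-linear span of the $da$ with $a\in E$.

\begin{cor}\label{distance}
We have $df\in L\,dE+gM$ iff $f-a\preceq g$ for some $a\in E$.
\end{cor}

\begin{proof}
If $a\in E$ and $0\ne f-a\preceq g$, then $df=da+(f-a)\dlog(f-a)$ lies in $L\,dE+gM$; the case $f=a$ is trivial. If $f-a\succ g$ for all $a\in E$, take $\partial$ as in Lemma~\ref{separate}. The $L$-linear map $\Omega_L\to L^*$ given by $dh\mapsto\partial h$ sends $L\,dE+gM$ into the maximal ideal of $L^*$, and it sends $df$ to $1$.
\end{proof}

\section{Ordering the Generators}\label{sec:order}

\noindent
\emph{In this section and the next, $L$ is an algebraically closed valued field with residue field $k$, of finite transcendence degree $r$ over $k$, and $z_1,\dots,z_m\in\OO$ include a transcendence basis of $L$.} Put $\Lambda:=\sum_l\OO\,dz_l$. Given $f_1,\dots,f_r\in L$ and $0\le i\le r$, let $E_i$ be the algebraic closure of $k(f_1,\dots,f_i)$ in $L$, and set
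\[
\Lambda_i\ :=\ \sum_{j\le i}\OO\,df_j,\qquad W_i\ :=\ \sum_{j\le i}L\,df_j\ =\ L\,dE_i .
\]
The aim of this section is the following.

\begin{prop}\label{order}
There is a transcendence basis $f_1,\dots,f_r$ of $L$, taken from $\{z_1,\dots,z_m\}$, such that:
\begin{enumerate}
\item[\textup{(i)}] $\Lambda_r=\Lambda$;
\item[\textup{(ii)}] for $1\le i\le r$ and every $b\in E_{i-1}$ there is an $a\in E_{i-1}$ with
\[
f_i-a\preceq f_i-b,\qquad da\in\Lambda_{i-1}.
\]
\end{enumerate}
\end{prop}

\noindent
The order of the $f_i$ matters. Let $y\prec1$, and let $z\ne0$ satisfy $z\prec y^N$ for all $N$. For $(f_1,f_2)=(y^2,y+z)$ the unique best approximation to $f_2$ in $E_1$ is $y$, and $dy\notin\Lambda_1$. For $(f_1,f_2)=(y+z,y^2)$ it is $f_1^2$, whose differential does lie in $\Lambda_1$.

\subsection*{Lattices}
A \emph{lattice} is a finitely generated $\OO$-submodule $N$ of $M$ that spans $\Omega_L$ over $L$. The lattices form a directed set under inclusion, with union $M$.

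Let $N$ be a lattice and $W$ a proper subspace of $\Omega_L$. The image of $N$ in $\Omega_L/W$ is free. Hence there is a $\rho=\rho(W,N)\in L^\times$, unique up to $\asymp$, such that for all $g\in L^\times$,
\[
\Lambda\subseteq W+gN\ \Longleftrightarrow\ \rho\preceq g .
\]
Enlarging $W$ or $N$ does not increase $\rho$ with respect to $\preceq$. At least one $z_l$ satisfies $dz_l\notin W+gN$ for all $g\prec\rho$, and we call such $z_l$ \emph{extremal} for $(W,N)$.

A sequence $f_1,\dots,f_r$ in $\{z_1,\dots,z_m\}$ is \emph{adapted} to $N$ if each $f_i$ is extremal for $(W_{i-1},N)$. Such sequences exist, by recursion on $i$, and they are transcendence bases since $df_i\notin W_{i-1}$. For an adapted sequence put $\rho_i:=\rho(W_{i-1},N)$ and $\rho_{r+1}:=0$, so that $\rho_1\succeq\cdots\succeq\rho_{r+1}$.

\begin{lemma}\label{adapted}
Let $f_1,\dots,f_r$ be adapted to $N$. Then
\[
W_i\cap\rho_iN\subseteq\Lambda_i\quad(1\le i\le r),\qquad \Lambda\subseteq\Lambda_i+\rho_{i+1}N\quad(0\le i\le r).
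\]
\end{lemma}

\begin{proof}
The second inclusion holds for $i=0$ by the definition of $\rho_1$. Let $i\ge1$ and assume the inclusions for smaller indices. Write $df_i=\lambda+\eta$ with $\lambda\in\Lambda_{i-1}$ and $\eta\in\rho_iN$; thus $\eta\in\Lambda_i$. Any $\omega\in W_i\cap\rho_iN$ has the form $c\eta+\omega'$ with $c\in L$ and $\omega'\in W_{i-1}$. If $c\succ1$, then $df_i\in W_{i-1}+c^{-1}\rho_iN$, contradicting extremality. So $c\in\OO$ and $\omega'\in W_{i-1}\cap\rho_iN$. This last module is zero if $i=1$. For $i>1$ it lies in $W_{i-1}\cap\rho_{i-1}N\subseteq\Lambda_{i-1}$. Hence $\omega\in\Lambda_i$.

Next let $\omega\in\Lambda$. The inductive assumption and the definition of $\rho_{i+1}$ give
\[
\omega=\lambda_1+\eta_1=\omega_2+\eta_2,\qquad \lambda_1\in\Lambda_{i-1},\quad \eta_1\in\rho_iN,\quad \omega_2\in W_i,\quad \eta_2\in\rho_{i+1}N .
\]
Then $\omega_2-\lambda_1=\eta_1-\eta_2\in W_i\cap\rho_iN\subseteq\Lambda_i$, and so $\omega\in\Lambda_i+\rho_{i+1}N$.
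\end{proof}

\subsection*{Proof of Proposition~\ref{order}}
There are only finitely many sequences of length $r$ in $\{z_1,\dots,z_m\}$. Hence one of them, $f_1,\dots,f_r$, is adapted to all members of a cofinal set $\mathcal N$ of lattices. Write $\rho_i(N)$ for $\rho(W_{i-1},N)$. Lemma~\ref{adapted} with $i=r$ gives (i).

For (ii), put $g:=f_i-b\ne0$. If $N\in\mathcal N$ contains $\dlog g$, then $df_i\in W_{i-1}+gN$, so $\rho_i(N)\preceq g$ by extremality. Let $j\le i$ be least such that $\rho_j(N)\preceq g$ for some $N\in\mathcal N$, and fix such an $N$. Then $df_i\in W_{j-1}+gM$, so Corollary~\ref{distance} yields $a\in E_{j-1}$ with $f_i-a\preceq g$.

Enlarge $N$ within $\mathcal N$ so that it contains $\dlog(f_i-a)$. We still have $\rho_j(N)\preceq g$, and so $df_i\in\Lambda_{j-1}+gN$ by Lemma~\ref{adapted}. Also $d(f_i-a)\in gN$. As $da\in W_{j-1}$, it follows that
\[
da\ \in\ \Lambda_{j-1}+(W_{j-1}\cap gN).
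\]
If $j=1$, this says $da=0$. If $j>1$, then $g\prec\rho_{j-1}(N)$ by the minimality of $j$, so $W_{j-1}\cap gN\subseteq\Lambda_{j-1}$ by Lemma~\ref{adapted}. In either case $da\in\Lambda_{j-1}\subseteq\Lambda_{i-1}$. \qed

\section{Constructing Coordinates}\label{sec:coord}

\noindent
\emph{We fix $f_1,\dots,f_r$ as in Proposition~\ref{order}.} For $a\in E_{i-1}$, the condition $da\in\Lambda_{i-1}$ means that the partial derivatives $\partial a/\partial f_j$ ($j<i$) lie in $\OO_{E_{i-1}}$.

Call an index $i\in\{1,\dots,r\}$ \emph{toric} if $\{v(f_i-b):b\in E_{i-1}\}$ has a largest element, and \emph{immediate} otherwise.

If $i$ is toric, Proposition~\ref{order} gives $a_i\in E_{i-1}$ with $da_i\in\Lambda_{i-1}$ such that $y_i:=f_i-a_i$ has this largest value. We fix $a_i$ once and for all. We have $vy_i\notin\Gamma_{E_{i-1}}$, since otherwise $a_i$ could be improved, the residue field being $k$. In particular $y_i\prec1$, and $\Gamma_{E_i}=\Gamma_{E_{i-1}}\oplus\Q\,vy_i$.

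If $i$ is immediate, then each $f_i-b$ with $b\in E_{i-1}$ has the same value as $a-b$, for any better approximation $a\in E_{i-1}$. Factoring polynomials over $E_{i-1}$ shows that $E_{i-1}(f_i)$ has value group $\Gamma_{E_{i-1}}$, and so does $E_i$.

Choose compatible roots of the $y_j$ with $j$ toric, and let $\fM_i$ be the product of the groups $y_j^{\Q}$ for toric $j\le i$. Then $v$ maps $\fM_i\subseteq E_i^\times$ isomorphically onto $\Gamma_{E_i}$. Put $\fM_i^+:=\fM_i\cap\OO$, $\fM:=\fM_r$, and $\fM^+:=\fM_r^+$.

\subsection*{Toric steps}

\begin{lemma}\label{toricstep}
If $i$ is toric, then $\OO_{E_i}=\OO_{E_{i-1}}[\fM_i^+]^{\hh}$.
\end{lemma}

\begin{proof}
Put $E:=E_{i-1}$ and $T:=\OO_E[\fM_i^+]^{\hh}$. Every nonzero element of $E[\fM_i]$ is a sum of terms $\theta\fm$ with $\theta\in\OO_E^\times$, $\fm\in\fM_i$, and with distinct values. Dividing by the term of least value shows that the element lies in $\fM_iT^\times$. Hence $T$ contains the valuation ring of $E(\fM_i)$, and (H3) applies.
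\end{proof}

\subsection*{Immediate steps}
\emph{In this subsection $i$ is immediate, $f:=f_i$, $E:=E_{i-1}$, and $F:=k(f_1,\dots,f_{i-1})$.} A \emph{radius} is an element $g\in\fM_{i-1}^+$ with $g\asymp f-b$ for some $b\in E$. For a radius $g$ the disc
\[
D_g\ :=\ \{c\in E:\ f-c\prec g\}
\]
is nonempty. Take $a\in D_g$ and set
\[
u:=(f-a)/g\prec1,\qquad T_g:=\OO_E[u]^{\hh}.
\]
The ring $T_g$ does not depend on $a$, and $T_g\subseteq T_{g'}$ for radii $g'\preceq g$. If $c\in E\setminus D_g$, then $a-c\succeq g$ and
\[
f-c\ =\ (a-c)\Big(1+\frac{g}{a-c}\,u\Big)\ \in\ E^\times T_g^\times .
\]
Consequently,
\begin{equation}\label{nozero}
P\in E[Y]\text{ has no zero in }D_g\quad\Longrightarrow\quad P(f)\in E^\times T_g^\times .
\end{equation}

\begin{lemma}\label{immstep}
$\OO_{E_i}=\bigcup_gT_g$, where $g$ ranges over the radii.
\end{lemma}

\begin{proof}
A nonzero $P\in E[Y]$ has no zero in $D_g$ once $g$ is small enough. So by \eqref{nozero} the henselian ring $\bigcup_gT_g$ contains $\OO_{E(f)}$. Now use (H3).
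\end{proof}

\noindent
The element $u$ need not lie in $F(f)$. To correct this we use a polynomial of least degree, in the manner of MacLane's key polynomials \cite{ML}.

\begin{lemma}\label{key}
For each radius $g$ there are $c\in D_g$ and $h\in F(f)$ with $h\in(f-c)T_g^\times$.
\end{lemma}

\begin{proof}
Let $Q\in F[Y]$ be nonzero of least degree with a zero $c\in D_g$. Then $Q'$ has no zero in $D_g$. Scale $Q(c+gY)$ by an element of $E^\times$ so that it has coefficients in $\OO_E$ and nonzero reduction in $k[Y]$. The order of this reduction at $0$ is the number of zeros of $Q$ in $D_g$, with multiplicity. If that order were at least $2$, then the derivative of the reduction would be nonzero and vanish at $0$, giving a zero of $Q'$ in $D_g$. Hence $Q=(Y-c)Q_1$, where $Q_1\in E[Y]$ has no zero in $D_g$. By \eqref{nozero} we have $Q'(f)/Q_1(f)\in E^\times T_g^\times$. Moreover,
\[
\frac{Q'(f)}{Q_1(f)}\ =\ 1+\sum_{c'}\frac{f-c}{f-c'}\ \asymp\ 1,
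\]
with $c'$ ranging over the zeros of $Q_1$. So this quotient is a unit of $T_g$, and $h:=Q(f)/Q'(f)$ is as required.
\end{proof}

\begin{lemma}\label{rational}
For each radius $g_0$ there is a radius $g\prec g_0$ with the following property. For any $a\in D_g$ and $u=(f-a)/g$ there are $\varepsilon\in\oo_E$ and $\tilde u\in F(f)$ with $\tilde u\in(u-\varepsilon)T_g^\times$.
\end{lemma}

\begin{proof}
Take $c_0,h_0$ for $g_0$ as in Lemma~\ref{key}, and let $g$ be the radius with $g\asymp f-c_0$. Then $g\prec g_0$ and $c_0\notin D_g$. Thus $f-c_0\in gT_g^\times$ by \eqref{nozero}, and so $h_0\in gT_g^\times$. Now take $c,h$ for $g$ as in Lemma~\ref{key}, and set $\tilde u:=h/h_0$ and $\varepsilon:=(c-a)/g$.
\end{proof}

\subsection*{Combining the steps}
The approximations $a_j$ for immediate $j$ are chosen from the top down.

\begin{prop}\label{coordinates}
Let $0\le i\le r$ and let $S\subseteq\OO_{E_i}$ be finite. Then for the immediate indices $j\le i$ there are $a_j\in E_{j-1}$ and $g_j\in\fM_{j-1}^+$ with $u_j:=(f_j-a_j)/g_j\prec1$ such that the rings
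\[
R_j\ :=\ k\big[\fM_j^+,\ (u_l)_{l\le j,\ l\text{ immediate}}\big]^{\hh}\qquad(0\le j\le i)
\]
satisfy:
\begin{enumerate}
\item[\textup{(i)}] $S\subseteq R_i$;
\item[\textup{(ii)}] $da_j\in\sum_{l<j}R_{j-1}\,df_l$ for $1\le j\le i$;
\item[\textup{(iii)}] for each immediate $j\le i$ there are $\varepsilon_j\in R_{j-1}\cap\oo$ and $\tilde u_j\in k(f_1,\dots,f_j)$ with $\tilde u_j\in(u_j-\varepsilon_j)R_j^\times$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $i$. For $i=0$ we have $\OO_{E_0}=k$. Let $i\ge1$ and $E:=E_{i-1}$.

Suppose $i$ is toric. By Lemma~\ref{toricstep} and (H1) there is a finite $S'\subseteq\OO_E$ with $S\subseteq k[S',\fM_i^+]^{\hh}$. Apply the inductive assumption to $S'$ together with the $\partial a_i/\partial f_l$ ($l<i$).

Suppose $i$ is immediate. Lemma~\ref{immstep} gives a radius $g_0$ with $S\subseteq T_{g_0}$. Let $g_i\prec g_0$ be as in Lemma~\ref{rational}. By Proposition~\ref{order}(ii) we can choose $a_i\in D_{g_i}$ with $da_i\in\Lambda_{i-1}$. Lemma~\ref{rational} then gives $\varepsilon_i$ and $\tilde u_i$. By (H1) there is a finite $S'\subseteq\OO_E$ such that $k[S',u_i]^{\hh}$ contains $S$ and the unit $\tilde u_i/(u_i-\varepsilon_i)$. Apply the inductive assumption to $S'$ together with $\varepsilon_i$ and the $\partial a_i/\partial f_l$ ($l<i$).
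\end{proof}

\section{Coarsening}\label{sec:coarse}

\noindent
We return to $X$ and $Z$. \emph{In this section and the next, $X=\operatorname{Spec}A$ with $A=k[z_1,\dots,z_m]$, and the algebraic closure $\bar K$ of $K$ carries a valuation $v$ with residue field $k$ whose valuation ring $\OO$ contains $A$. We fix finitely many generators $b$ of the ideal of $Z$, let $t$ be one of least value, and assume $t\prec1$.}

A chart may only modify $X$ along $t=0$, and so it cannot see values beyond the multiples of $vt$. We therefore coarsen $v$ by the convex subgroup generated by $vt$. The resulting valuation ring and its maximal ideal are
\[
\dot\OO:=\OO[1/t],\qquad \dot\oo:=\{h\in\bar K:\ h\prec t^N\text{ for all }N\in\N\}.
\]
The residue field $\dot K:=\dot\OO/\dot\oo$ is an algebraically closed valued field with valuation ring $\OO/\dot\oo$. Let $\dot h$ denote the residue of $h\in\dot\OO$, and put $\fp:=A\cap\dot\oo$. As $t\notin\fp$, the variety $X$ is smooth at $\fp$.

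Let $\dot L$ be the algebraic closure of $k(\dot z_1,\dots,\dot z_m)$ in $\dot K$, and $r$ its transcendence degree. Choose $f_1,\dots,f_r$ among the $z_l$ so that $\dot f_1,\dots,\dot f_r$ is as in Proposition~\ref{order} for $\dot L$ and the $\dot z_l$. The algebraic closure $L$ of $k(f_1,\dots,f_r)$ in $\bar K$ lies in $\dot\OO$, and the residue map restricts to an isomorphism $L\to\dot L$ of valued fields. So for $h\in A_\fp$ there is a unique $\bar h\in L$ with $h-\bar h\in\dot\oo$.

We apply Section~\ref{sec:coord} to $L$, the $\bar z_l$, and $f_1,\dots,f_r$, and use its notation. Let $\tau\in\fM$ satisfy $\tau\asymp t$. Note that the multiples of $v\tau$ are cofinal in $\Gamma_L$.

\subsection*{The normal directions}

\begin{lemma}\label{extend}
There are $f_{r+1},\dots,f_n$ among the $z_l$ such that $df_1,\dots,df_n$ is a basis of the $\OO$-module $\sum_l\OO\,dz_l\subseteq\Omega_{\bar K}$.
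\end{lemma}

\begin{proof}
A finitely generated torsion-free $\OO$-module is free, and a basis can be extracted from any generating set. So it suffices to show that if
\[
\omega=c_1df_1+\cdots+c_rdf_r\ \in\ \sum_l\OO\,dz_l\qquad(c_i\in\bar K),
\]
then all $c_i\in\OO$. Since $\Omega_{A_\fp}$ is free, we have $\sum_l\dot\OO\,dz_l=\Omega_{A_\fp}\otimes\dot\OO$. Reduction maps this module to $\Omega_{\dot L}\otimes\dot K$, which has basis $d\dot f_1,\dots,d\dot f_r$. If some $c_i\notin\dot\OO$, then dividing $\omega$ by a $c_i$ of least value and reducing gives a nontrivial linear relation between the $d\dot f_i$. So all $c_i\in\dot\OO$. Reducing $\omega$ itself and using Proposition~\ref{order}(i) gives $\dot c_i\in\OO/\dot\oo$, that is, $c_i\in\OO$.
\end{proof}

\noindent
Fix such $f_{r+1},\dots,f_n$. As $\dot\OO$ dominates $A_\fp$, the forms $df_1,\dots,df_n$ are also a basis of $\Omega_{A_\fp}$. Thus $A$ is \'etale over $k[f_1,\dots,f_n]$ at $\fp$, and $\partial z_l/\partial f_j\in A_\fp\cap\OO$ for all $l,j$. For $j>r$ put
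\[
a_j:=\bar f_j\in\OO_L,\qquad y_j:=f_j-a_j\in\dot\oo .
\]
Then $da_j\in\sum_{l\le r}\OO_L\,df_l$ by Proposition~\ref{order}(i). For $N\in\N$ set
\[
T^{(N)}:=\OO_L\big[y_{r+1}/\tau^N,\dots,y_n/\tau^N\big]^{\hh},\qquad T:=\bigcup_NT^{(N)},
\]
and let $P\subseteq\dot\oo$ be the ideal of $T$ generated by all the $y_j/\tau^N$ with $j>r$.

\begin{lemma}\label{tube}
We have $T=\OO_L+P$ and $LP=P$. The ring $L+P$ is local with maximal ideal $P$, and $h-\bar h\in P$ for all $h\in A_\fp$. In particular, $A_\fp\cap\OO\subseteq T$.
\end{lemma}

\begin{proof}
The first equality holds because $\OO_L$ is henselian, and the second because the multiples of $v\tau$ are cofinal in $\Gamma_L$. Since $1+P$ is a multiplicative group, $L+P$ is local with maximal ideal $P$.

We check that $L+P$ is henselian. It is enough to find a zero in $P$ of each polynomial $\Phi(Y)=p+Y+c_2Y^2+\cdots+c_dY^d$ with $p\in P$ and $c_i\in L+P$. Take a nonzero $g\in\OO_L$ with all $gc_i\in T$. Then
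\[
\Phi(gY)/g\ =\ p/g+Y+gc_2Y^2+\cdots+g^{d-1}c_dY^d\ \in\ T[Y]
\]
has a zero in the maximal ideal of the henselian ring $T$. This zero is a unit multiple of $p/g$, so it lies in $P$.

Now $L+P$ contains $f_1,\dots,f_n$. By \'etaleness, the morphism $A_\fp\to L$ given by $h\mapsto\bar h$ lifts to a morphism $A_\fp\to L+P$ over $k[f_1,\dots,f_n]$. Such a lift with values in $\dot\OO$ is unique, so it is the inclusion.
\end{proof}

\subsection*{A monomial chart in $\bar K$}
Consider tuples $x=(x_1,\dots,x_e)$ and $u=(u_1,\dots,u_{n-e})$ in $\oo$ that together form a transcendence basis of $\bar K$, with $vx_1,\dots,vx_e$ linearly independent over $\Q$. Put $R:=k\langle x,u\rangle$, and let $\Omega(x,u)\subseteq\Omega_{\bar K}$ be the free $R$-module with basis the $\dlog x_l$ and the $du_j$. We say that $(x,u)$ is \emph{good} if:
\begin{enumerate}
\item[(G1)] $R$ contains $A$ and the quotients $b/t$;
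\item[(G2)] $t\in x^\gamma R^\times$ for some $\gamma\in\N^e$ with all entries positive;
\item[(G3)] for $j=1,\dots,n$, the $j\times j$ minors of the matrix expressing $dz_1,\dots,dz_m$ in the above basis generate an ideal of the form $x^{\gamma_j}R$ with $\gamma_j\in\N^e$.
\end{enumerate}
Neither $R$ nor $\Omega(x,u)$ changes if we multiply the $x_l$ by units of $R$, or replace $u$ by another tuple that completes $x$ to a regular system of parameters of $R$. So these operations preserve goodness.

\begin{prop}\label{good}
There is a good pair $(x,u)$ with $u$ in $K$ such that
\[
\Pi\ :=\ \{\gamma\in\Z^e:\ x^\gamma\in K^\times R^\times\}
\]
has finite index in $\Z^e$.
\end{prop}

\begin{proof}
For $j>r$ let $Q_j$ be the minimum polynomial of $a_j$ over $k(f_1,\dots,f_r)$. Then $Q_j(f_j)/Q_j'(f_j)=y_j\theta_j$, where $\theta_j$ is a rational function of $y_j$ over $L$ with value $1$ at $0$. So $\theta_j\in1+P$. By Lemma~\ref{tube} we can fix $N$ such that $T^{(N)}$ contains
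\begin{equation}\label{list}
z_l,\qquad \partial z_l/\partial f_j,\qquad b/t,\qquad t/\tau,\qquad \theta_j
\end{equation}
for all relevant $l$, $j$, $b$. For $j>r$ set
\[
g_j:=\tau^N,\qquad u_j:=y_j/g_j,\qquad \tilde u_j:=\frac{Q_j(f_j)}{t^NQ_j'(f_j)}\ =\ u_j\,\theta_j\,(\tau/t)^N\ \in\ K .
\]
Take $h_1,\dots,h_e\in k(f_1,\dots,f_r)$ whose values form a basis of $\Gamma_L$ over $\Q$, and $\fm_l\in\fM$ with $\fm_l\asymp h_l$. By (H1) there is a finite $S\subseteq\OO_L$ such that $k[S,u_{r+1},\dots,u_n]^{\hh}$ contains the elements \eqref{list}. Add to $S$ the $h_l/\fm_l$ and the $\partial a_j/\partial f_l$ with $l\le r<j$, and apply Proposition~\ref{coordinates} to $S$, with $i=r$.

We now have $y_j=f_j-a_j$ for all $j\le n$. For the $e$ toric indices, $y_j\in\fM^+$; put $\mu_j:=y_j$. For the other indices, $y_j=g_ju_j$; put $\mu_j:=g_j$. Let $u$ be the tuple of all these $u_j$.

By Lemma~\ref{perron} and (H1), the ring $k[\fM^+,u]^{\hh}$ is the directed union of the rings $k\langle x,u\rangle$, where $x$ ranges over the bases of the $\Q$-vector space $\fM$ that lie in $\oo$. Fix one such basis $x^0$, and $N_0\in\N$ with $\tau^{N_0}\preceq x^0_l$ for all $l$. Choose $x$ so that:
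\begin{enumerate}
\item[(a)] $R=k\langle x,u\rangle$ contains $S$, the elements \eqref{list}, and the coefficients and units in Proposition~\ref{coordinates}(ii),(iii); moreover, $\varepsilon_j\in k\langle x,(u_l)_{l<j}\rangle$ for immediate $j$;
\item[(b)] the following are of the form $x^\gamma$ with $\gamma\in\N^e$: the $\mu_j$, those $\mu_i/\mu_j$ and $\fm_l^{\pm1}$ that lie in $\OO$, and $\tau$, $x_l^0$, $\tau^{N_0}/x_l^0$.
\end{enumerate}
Then (G1) holds. Each $x_l$ occurs in some $x^0_{l'}$, because $x^0$ is a basis. So $x_l$ divides $\tau^{N_0}$, which gives (G2).

For (G3), note that each $da_j$ lies in $\sum_{l<j}R\,df_l$. Hence
\[
\sum_lR\,dz_l\ =\ \sum_jR\,df_j\ =\ \sum_jR\,dy_j .
\]
We have $dy_j=\mu_j\omega_j$, where $\omega_j:=\dlog y_j$ for toric $j$, and $\omega_j:=du_j+u_j\dlog g_j$ otherwise. The $y_j$ with $j$ toric form a basis of $\fM$, so $\omega_1,\dots,\omega_n$ is a basis of $\Omega(x,u)$. By (b) the $\mu_j$ are totally ordered by divisibility in $R$. Thus each ideal of minors is generated by a product of some of the $\mu_j$, and $(x,u)$ is good.

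By (a) and Proposition~\ref{coordinates}(iii), the passage from $(x,u)$ to $(x,\tilde u)$ is triangular with unit diagonal entries modulo the square of the maximal ideal. So $(x,\tilde u)$ is a regular system of parameters of $R$, and it is good, with $\tilde u$ in $K$. Finally, $\fm_l\in h_lR^\times$ for $l=1,\dots,e$, so $\Pi$ has finite index.
\end{proof}

\section{Descent}\label{sec:descent}

\noindent
Let $(x,u)$, $R$ and $\Pi$ be as in Proposition~\ref{good}. It remains to move $x$ into $K$.

Choose a basis $\gamma_1,\dots,\gamma_e$ of $\Pi$ and units $\theta_l$ of $R$ with $x^{\gamma_l}\theta_l\in K$. Scaling by constants, we may assume that $\theta_l\in1+(R\cap\oo)$. This group is uniquely divisible, so after multiplying the $x_l$ by suitable elements of it we have $x^{\gamma_l}\in K$ for all $l$. Then
\[
x^\gamma\in K\ \Longleftrightarrow\ \gamma\in\Pi\qquad(\gamma\in\Z^e).
\]
Let $C:=k\big[u,\ (x^\gamma)_{\gamma\in\Pi\cap\N^e}\big]$.

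\begin{lemma}\label{invariants}
$K\cap R\subseteq C^{\hh}$.
\end{lemma}

\begin{proof}
The field $K(x)$ is a Kummer extension of $K$. Its Galois group $G$ fixes $u$ and multiplies each $x_l$ by roots of unity. Every character of $G$ is the character of some $x^\gamma$, and $k[x,u]^G=C$. Let $B$ be the integral closure of $k[x,u]$ in $K(x)$, and let $H$ be the stabilizer in $G$ of the maximal ideal $\fq:=B\cap\oo$. By (G1) the field $K(x)$ lies in the fraction field of $R$, so Lemma~\ref{etale} applies.

We claim that $H=G$. Let $\chi$ be a character of $G$ that is trivial on $H$, and take $\gamma$ with $\pi(x^\gamma)=\chi(\pi)x^\gamma$ for all $\pi\in G$. Choose $c\in B$ with $c\equiv1\bmod\fq$ and $c\in\pi(\fq)$ for all $\pi\in G\setminus H$. Put
\[
\theta\ :=\ \sum_{\pi\in G}\chi(\pi)\,\pi(c).
\]
Then $\theta\equiv|H|\bmod\fq$, so $\theta\in R^\times$. Also $\theta x^\gamma$ is $G$-invariant, so it lies in $K$. Hence $\gamma\in\Pi$, and $\chi$ is trivial. This proves the claim.

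Thus $G$ acts on $B_\fq=K(x)\cap R$ and on its henselization $R$, fixing $K\cap R$. The ring $k[x,u]$ is finite over $C$, with a single prime above $C\cap\oo$. So $R$ is obtained from $k[x,u]$ by flat base change from $C$ to its henselization at $C\cap\oo$. Taking invariants commutes with flat base change, and therefore $R^G=C^{\hh}$.
\end{proof}

\begin{prop}\label{goodK}
There is a good pair $(x',u)$ with $x'$ and $u$ in $K$.
\end{prop}

\begin{proof}
Order $\Pi$ by the values of the $x^\gamma$. The monoid $\Pi\cap\N^e$ is finitely generated. So Lemma~\ref{perron} gives $x'_1,\dots,x'_e\in K\cap\oo$, corresponding to a basis of $\Pi$, such that $C\subseteq k[x',u]$. Put $R':=k\langle x',u\rangle$. Then $K\cap R\subseteq R'$ by Lemma~\ref{invariants}, which gives (G1).

Let $N$ be the index of $\Pi$, let $x''_l$ be an $N$th root of $x'_l$, and put $R'':=k\langle x'',u\rangle$. Each $x_l^N$ lies in $C$, so each $x_l$ is a constant multiple of a monomial in $x''$ with exponents in $\N$. The matrix of these exponents is invertible over $\Q$. Hence $R''$ contains both $R$ and $R'$, and $\Omega(x,u)$ and $\Omega(x',u)$ generate the same $R''$-module $\Omega(x'',u)$. Also, every $x''_l$ occurs in some $x_{l'}$. It follows that $(x'',u)$ is good, and that each ideal of minors for $(x',u)$ generates the corresponding ideal for $(x'',u)$.

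The ring $R''$ is local, so this last ideal is generated by one of the minors for $(x',u)$, and by faithful flatness of $R''$ over $R'$ that minor generates the ideal for $(x',u)$. Finally, $R'$ is the ring of invariants of $R''$ under multiplication of the $x''_l$ by $N$th roots of unity. So if an element of $R'$ is a monomial in $x''$ times a unit of $R''$, then this monomial is a monomial in $x'$, and the unit lies in $R'$. Applied to $t$ and to the generating minors, this gives (G2) and (G3).
\end{proof}

\subsection*{Proof of the theorem}
Let $X$ be arbitrary again, and let $v$ be a valuation of $K$ over $k$ with a center on $X$. Replacing $X$ by an affine neighborhood of that center, we may assume $X=\operatorname{Spec}A$ with $A\subseteq\OO_v$. Compose $v$ with a valuation of its residue field that is nonnegative on the image of $A$ and has residue field $k$. This shrinks the valuation ring, so any chart on which the composite is centered will do for $v$. We may thus assume that $v$ has residue field $k$, and we extend it to $\bar K$.

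If the center of $v$ is not in $Z$, take $U:=X\setminus Z$. Otherwise we are in the setting of Section~\ref{sec:coarse}, and Proposition~\ref{goodK} gives a good pair $(x',u)$ in $K$. Let $B$ be the integral closure of $k[x',u]$ in $K$. By Lemma~\ref{etale}, the local ring of $B$ at the center of $v$ is $K\cap k\langle x',u\rangle$, and $B$ is \'etale over $k[x',u]$ there. By faithful flatness, (G1)--(G3) hold in this local ring. They therefore hold on an affine neighborhood $U\subseteq\operatorname{Spec}B$ of the center on which $(x',u)$ are \'etale coordinates.

The variety $U$ is smooth, and (G1) gives a birational morphism $\sigma\colon U\to X$. By (G1) and (G2),
\[
D\ =\ \sigma^{-1}(Z)\ =\ \{t=0\}\ =\ \{x_1'\cdots x_e'=0\},
\]
which is a simple normal crossings divisor. By (G3), all the $J_j$ are generated by monomials in $x'$. In particular $J_n$ is the unit ideal on $U\setminus D$, so $\sigma$ is \'etale there. A birational \'etale morphism of varieties is an open immersion. Thus $\sigma$ is a chart, it is monomial at all of its points, and $v$ is centered on it. \qed

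\section{Finite Coverings}\label{sec:cover}

\noindent
We first complete a chart to a resolution.

\begin{lemma}\label{complete}
For every chart $U\to X$ there is a resolution $X'\to X$ that contains $U$ as an open subvariety over $X$.
\end{lemma}

\begin{proof}
Glue $U$ and $X\setminus Z$ along $U\setminus D$. The graph of the gluing map is closed in $U\times(X\setminus Z)$, so the result is a variety $V$ over $X$. Nagata's compactification theorem \cite{N} embeds $V$ as a dense open set in a variety that is proper over $X$. Over $X\setminus Z$ this compactification is separated and has a section with dense image, so it is an isomorphism there. Blow up the reduced preimage of $Z$; this does not change $V$. Then take a log resolution that is an isomorphism over the locus where the variety is smooth and this divisor has simple normal crossings, as provided by \cite{Sz}.
\end{proof}

\subsection*{Proof of the corollary}
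The valuations of $K$ over $k$ that are centered on $X$ form a quasi-compact space, in which those centered on a given chart form an open set. By the theorem, finitely many monomial charts $U_1,\dots,U_p$ account for all of them. Embed each $U_i$ in a resolution $X_i$ by Lemma~\ref{complete}. This proves the first statement.

Let $k=\C$, and let $Y$ be the closure of the diagonal copy of $X\setminus Z$ in the fiber product of the $X_i$ over $X$. Every point of $Y$ is the center of a valuation of $K$, so the preimages $V_i\subseteq Y$ of the $U_i$ cover $Y$. The morphism $Y\to X$ is proper and surjective. The preimage of a compact subset of $X(\C)$ is thus compact, and so it is a union of compact subsets of the open sets $V_i(\C)$. Their images in the $U_i(\C)$ are as required. \qed

\begin{remark}
Let $X$ be a complex projective variety. Two finite sets of generators of the pulled-back cotangent sheaf define Hermitian forms that are locally comparable. So in Hsiang--Pati coordinates the pullback of the Fubini--Study metric is locally quasi-isometric to
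\[
\sum_i\big|d(x^{\alpha_i})\big|^2+\sum_j\big|d(x^{\beta_j}u_j)\big|^2 .
\]
By the corollary, $X(\C)$ is covered by the images of finitely many coordinate polydiscs on which the metric has this form, and each of these polydiscs maps injectively to $X(\C)$ outside its boundary divisor.
\end{remark}

\end{document}
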